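# Uniqueness of compact soliton limits of the Ricci flow in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if one tangent flow of a closed four-dimensional Ricci flow at a singular point is a compact shrinking soliton, possibly with orbifold singularities, then it is the only tangent flow there. The same holds for the backward limit of a noncollapsed ancient flow. Nothing is assumed about the curvature of the flow, the bubbles which form at the orbifold points, or the integrability of deformations. The main step is a gradient inequality for Perelman's entropy which remains valid under bubbling.

**Subj. Class:** differential geometry.

## 1 Introduction

A noncollapsed sequence of normalized Einstein four-manifolds with bounded diameter and bounded $L^2$ curvature subconverges to an orbifold ([An], [BKN]). Cao and Sesum [CS] obtained such a theorem for Kähler–Ricci solitons, X. Zhang [Zh] for compact shrinking solitons
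$$Ric+\nabla^2f=g,\tag{1.1}$$
and Haslhofer and Müller [HM] for complete ones. The question which motivates [Zh] is whether a solution of the Ricci flow has a limit, and what that limit is. Bamler ([Ba1]–[Ba3]) has identified the subsequential limits in dimension four as orbifold solitons. We show that the flow itself converges as soon as one of these limits is compact.

Let $g(t)$, $t<0$, be a Ricci flow on a closed connected four-manifold $M$, and put $\tau=-t$. Let $d\nu=(4\pi\tau)^{-2}e^{-f}dV$ be a conjugate heat kernel based at time $0$, that is, a limit of kernels based at points $(x_j,t_j)$ with $t_j\uparrow0$. Divide the metric by $2\tau$, use the time $s=-\frac12\log 2\tau$, and pull back by the flow of $-\nabla f$. Then $d\nu=(2\pi)^{-2}e^{-f}dV$ is independent of $s$, and by [Pe]
$$\partial_sg=-2E,\qquad E=Ric+\nabla^2f-g,\tag{1.2}$$
$$\mathcal W(s)=\int\Big(\tfrac12(R+|\nabla f|^2)+f-4\Big)d\nu,\qquad \mathcal W'(s)=\int|E|^2d\nu .\tag{1.3}$$

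By [Ba3, §2], every sequence $s_i\to+\infty$ has a subsequence along which $(M,g(s_i),\nu)$ converges to a complete orbifold $X$ with isolated singularities, called a *tangent flow*. It satisfies
$$E=0,\qquad R+|\nabla f|^2=2(f-\mu),\tag{1.4}$$
where $\mu=\lim\mathcal W$. The same is true for $s_i\to-\infty$ if the flow is ancient and Perelman's functional $\mu(g(t),\cdot)$ is uniformly bounded below. We call such an ancient flow noncollapsed.

**Theorem 1.1** *Let $g(t)$ be a Ricci flow on a closed four-manifold, and $\nu$ a conjugate heat kernel based at time $0$.*

*(1) If one tangent flow $X$ for $s\to+\infty$ is compact, then every such tangent flow is isometric to $X$, and $(M,g(s),\nu)$ converges to $X$ as $s\to+\infty$.*

*(2) If the flow is ancient and noncollapsed, the same holds for $s\to-\infty$.*

**Remark 1.2** Convergence has two parts. The metric measure spaces converge in the Gromov–Prokhorov distance. Moreover, there are embeddings into $M$ of an exhaustion of the regular part of $X$, under which $(g,f)(s_i+s)$ converges smoothly to the soliton, uniformly for $s\in[0,1]$. Ancient flows with singular compact $X$ were constructed in [DO2]. We do not treat noncompact tangent flows.

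A limit of spaces of bounded diameter has bounded diameter, so part (1) gives the following.

**Corollary 1.3** *Let a solution of $\partial_sg=-2Ric+2g$ on a closed four-manifold exist for all $s\ge0$, with $\liminf_{s\to\infty}\operatorname{diam}g(s)<\infty$. Then it converges, modulo diffeomorphisms and in the sense of Remark 1.2, to a compact orbifold soliton.*

Theorem 1.1 rests on a gradient inequality. Write $\log_K$ for the $K$-fold logarithm. Put $\psi_K(w)=1/\log_K(1/w)$ for sufficiently small $w$, and extend it linearly. Fix
$$\psi=\sum_{K\ge1}c_K\psi_K$$
with $c_K>0$ decreasing so fast that the sum converges. Then $\psi$ is increasing and concave, $\psi(0)=0$, and $w\psi'(w)$ is increasing.

**Theorem 1.4** *Let $(M_i,g_i(t),\nu_i)$ be closed four-dimensional flows on $[-2,0)$ as above, with $\mu(g_i(-2),\tau)\ge-Y$ for $\tau\le4$. Suppose that for $s\in[0,1]$ they converge smoothly on the regular part of a compact orbifold with isolated singularities satisfying (1.4), and that $\mathcal W_i\to\mu$ on $[0,1]$. Put*
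$$\delta_i^2=\mathcal W_i(1)-\mathcal W_i(0),\qquad w_i=\min_{[0,1]}|\mathcal W_i-\mu| .$$
*Then for large $i$, either $w_i=0$ or $\delta_i\,\psi'(w_i)\ge1$.*

Uniqueness of tangent flows is known for smooth compact limits ([Se], [SW], [Ac], [CMZ]), for cylindrical limits ([CM], [LW], [FL]), for smooth asymptotically conical limits [LYZ], and for the Kähler–Ricci flow on Fano manifolds [CSW]. In the smooth compact case one writes the flow as a small perturbation of its limit and uses Simon's method [Si]. Near an orbifold this is impossible, because $M$ carries trees of Ricci-flat ALE bubbles at uncontrolled scales ([AC], [BY], [Oz]), and these bubbles are not classified. Łojasiewicz inequalities are known on a single ALE space [DO1], and near simple bubble trees in other variational problems [MRS].

We reduce the entropy to a function of the neck lengths $T_j$ and finitely many other parameters. This function need not be analytic in $e^{-T_j}$, but it has an expansion in $T_j^le^{-kT_j}$ with Gevrey bounds. We prove an inequality of Kurdyka's type [Ku] for such functions. The use of the Phragmén–Lindelöf principle for such expansions comes from Ilyashenko's work on limit cycles [Il]; see also [KRS], [OA]. The selection of extremal points follows an idea used in [Wi]. No result of these papers is assumed.

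Section 2 contains the facts we quote and a convergence criterion. In Section 3 we construct the bubble tree, and in Section 4 the reduced function. Theorems 1.4 and 1.1 are proved in Section 5. The finite-dimensional inequality is proved in Section 6.

## 2 Preliminary Results

For flows as in Theorem 1.4 and $s\in[0,1]$ we use three facts. The constants depend on $Y$.

**(F1)** We have $R\ge-C$ and $f\ge-C$ [Ba1]. The Poincaré inequality $\operatorname{Var}_\nu\phi\le\int|\nabla\phi|^2d\nu$ holds [HN]. Also $\int_0^1\!\int(R^2+|\nabla f|^4+f^2)\,d\nu\,ds\le C$ [Ba3, §6].

**(F2)** Suppose $|Rm|\le r^{-2}$ on $B(x,r)$ at one time, with $r\le1$. Then on $B(x,r/2)$ the injectivity radius is at least $cr$, and
$$|\nabla^kRm|\le C_kr^{-2-k},\qquad|\nabla^ke^{-f}|\le C_kr^{-k}.$$
This follows from noncollapsing and pseudolocality [Pe], backward pseudolocality [Ba3, §2], and interior parabolic estimates.

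**(F3)** Suppose $r_i\to0$, $|Rm|\le r_i^{-2}$ on $B(x_i,r_i)$, and $r_i^2R(x_i)\to0$. Then a subsequence of the time slices $(M_i,r_i^{-2}g_i,x_i)$ converges smoothly on the regular part of a complete Ricci-flat orbifold with isolated singularities.

To obtain (F3), integrate $(\partial_t-\Delta)R=2|Ric|^2$ against the conjugate heat kernel based at $x_i$. The weighted space-time integral of $|Ric|^2$ then tends to zero in the rescaled flows. By [Ba3, §2] the limit is static, is such an orbifold in dimension four, and is attained smoothly on its regular part. Pseudolocality extends the convergence to the final time.

Consider the functional
$$S=\int\big(R+|\nabla f|^2+2(f-3-\mu)\big)e^{-f}dV .$$
Along the flow $S=8\pi^2(1+\mathcal W-\mu)$. With $Q=2\Delta f-|\nabla f|^2+R+2(f-4-\mu)$ we have
$$dS(\dot g,\dot f)=\int\big(-\langle E,\dot g\rangle+Q(\tfrac12\operatorname{tr}\dot g-\dot f)\big)e^{-f}dV,\tag{2.1}$$
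$$dQ=2\operatorname{div}_fE,\qquad R+|\nabla f|^2=2(f-\mu)+2\operatorname{tr}E-Q.\tag{2.2}$$
In terms of $h=e^{-f}g$ and $P(f)=2(f-3-\mu)e^f$,
$$S=\int\big(R_h-\tfrac12|df|_h^2+P(f)\big)dV_h .$$
Let $\mathcal R$ be the gradient of $S$ in the variables $(h,f)$. Where $f$ is bounded, $\mathcal R$ is pointwise equivalent both to $(E,Q)$ and to
$$\big(Ric_h-\tfrac12df\otimes df+\tfrac12Ph,\ \ \Delta_hf+P'\big).\tag{2.3}$$

For a single flow put $\delta(s)^2=\mathcal W(s+1)-\mathcal W(s)$.

**Proposition 2.1** *Let $X,X'$ be the tangent flows along $s_i,s_i'$. If $\int_{s_i}^{s_i'}\delta(s)\,ds\to0$, there is a measure-preserving isometry between $X$ and $X'$.*

**Proof:** For a smooth function $\phi$ on $M$, let $v_s(\sigma)$, $0\le\sigma\le1$, solve
$$\partial_\sigma v=\Delta_{f,g(s+\sigma)}v+\phi,\qquad v(0)=0 .$$
The homogeneous equation is the heat equation of the Ricci flow. Its solutions satisfy $|\nabla v(\sigma)|\le C\sigma^{-1/2}\sup|v(0)|$ by the maximum principle. Hence $|\nabla v_s|\le C\sup|\phi|$.

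Since $\nu$ is fixed, $\dot v=\partial_sv_s$ solves $\partial_\sigma\dot v=\Delta_f\dot v+2\operatorname{div}_f(E\nabla v)$. The energy inequality gives $\|\dot v\|_{L^2(\nu)}\le C\delta(s)\sup|\phi|$. So $v_{s_i}-v_{s_i'}\to0$ in $L^2(\nu)$, uniformly for $|\phi|\le1$.

Let $a_i,a_i'$ be the inverses of the embeddings in Remark 1.2. A subsequence of $(a_i,a_i')_*\nu$ converges to a coupling $\pi$ of the measures of $X$ and $X'$. Take $\phi\in C_c^\infty(\operatorname{Reg}X)$ and apply the above to $\phi\circ a_i$. Let $\phi'$ be a weak limit of these functions on $X'$.

The two sequences of solutions subconverge locally uniformly to Lipschitz solutions on $X$ and $X'$. Points have zero capacity, so the limits are $\int_0^\sigma e^{t\Delta_f}\phi\,dt$ and $\int_0^\sigma e^{t\Delta_f}\phi'\,dt$. They agree $\pi$-almost everywhere. Differentiating in $\sigma$ gives
$$(e^{\sigma\Delta_f}\phi)(x)=(e^{\sigma\Delta_f}\phi')(x')\quad\text{for $\pi$-almost every }(x,x').$$
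The case $\sigma=0$, and the same statement with $X,X'$ exchanged, show that $\pi$ is the graph of a measure isomorphism $\Psi:X'\to X$. It intertwines the heat semigroups.

Let $\phi$ be smooth, compactly supported, and locally constant near the singular points. Then $\phi\circ\Psi$ lies in the domain of every power of $\Delta_f$, so it is smooth on $\operatorname{Reg}X'$. From $2|\nabla\phi|^2=\Delta_f\phi^2-2\phi\Delta_f\phi$ we get $|\nabla(\phi\circ\Psi)|=|\nabla\phi|\circ\Psi$. Approximating distance functions, we see that $\Psi$ has a $1$-Lipschitz representative. So does its inverse. $\Box$

We now define the class which will contain the reduced entropy. For $a\ge2$ let $\Omega_a=\{|\operatorname{Im}T|<\operatorname{Re}T-a\}$, and let $\mathbf E$ be a Banach space. A holomorphic map $F:\Omega_a\to\mathbf E$ belongs to $\mathcal G(\mathbf E)=\mathcal G_{a,A}(\mathbf E)$ if there are polynomials $F_k(T)$ such that, with
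$$R_kF=e^{kT}\Big(F-\sum_{j<k}F_je^{-jT}\Big),$$
the following norm is finite:
$$\sup_{k\ge0,\ T\in\Omega_a}(1+k)^2(k+|T|)^{-Ak}\big(|F_k(T)|+|R_kF(T)|\big).\tag{2.4}$$
This is a Banach space. By the Leibniz rule, a bounded $m$-linear map acts on these spaces with its norm multiplied by at most $C^m$, where $C$ is absolute. Iteration gives $\mathcal G^N(\mathbf E)$ in the variables $T_1,\dots,T_N$. Their order is irrelevant, since the operations in different variables commute.

A *box* is a set $U=\Omega_a^N\times D$, where $D$ is a polydisc with real centre $z^*$. Let $\mathcal A(U)$ be the ring of functions which lie in $\mathcal G^N(H^\infty(D))$ for some $A$ and are real at real points. By Cauchy's estimate, their derivatives belong to $\mathcal A(U')$ for every strictly smaller box $U'$. Each $G\in\mathcal A(U)$ has a limit $G_\infty$ at $(\infty,z^*)$. At real points put
$$\|\nabla G\|^2=|\partial_zG|^2+\sum_je^{T_j}|\partial_{T_j}G|^2 .$$
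The expansion of $(\partial_{T_j}G)^2$ begins with $e^{-2T_j}$, so $\|\nabla G\|^2\in\mathcal A(U')$.

**Theorem 2.2** *Let $G\in\mathcal A(U)$, and let $p_i\to(\infty,z^*)$ be real points with $G(p_i)\ne G_\infty$. Then*
$$\|\nabla G\|(p_i)\;\psi'\big(|G(p_i)-G_\infty|\big)\to\infty .$$

The proof is given in Section 6. No power can replace $\psi$ in this class. For $G=e^{-T}(1+zT)$ and $z=1/(1-T)$, the quantity $\|\nabla G\|$ is comparable to $|G|\log^2|G|$.

## 3 Bubble trees for almost solitons

Fix a sequence as in Theorem 1.4 with $w_i>0$. We pass to subsequences freely and usually omit $i$. By (1.3) and (F1) there is a time $s\in[0,1]$ at which
$$\int|E|^2d\nu\le4\delta_i^2,\qquad\int(R^2+|\nabla f|^4+f^2)\,d\nu\le C.\tag{3.1}$$
We work at this time, and put
$$w=|\mathcal W_i(s)-\mu|,\qquad\delta=\delta_i+w .$$
Thus $0<\delta\to0$.

Fix base points converging to a regular point of the limit $X$. Call a path $\gamma(u)$, $0\le u\le u_1\le\log^2\delta$, from the base point *$L$-descending* if there is a function $0<r(u)\le1$ such that $r(0)\ge1/L$, $|Rm|\le r^{-2}$ on $B(\gamma,r)$, and
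$$|\gamma'|\le r,\qquad|r'|\le r,\qquad r(u')\le Le^{-(u'-u)/L}r(u)\quad(u'\ge u).$$

**Lemma 3.1** *For large $i$, along an $L$-descending path, the following hold on the balls $B(\gamma,cr)$:*
$$|f|\le C,\qquad\|E\|_{L^2}+\|Q-\bar Q\|_{L^2}\le C\delta,$$
$$r^{2+k}|\nabla^k(E,Q-\bar Q)|\le C_k\delta^{9/10},\qquad r^2(|R|+|\nabla f|^2)\le C(r^2+\delta^{9/10}).$$
*Here $\bar Q\to0$ is the mean of $Q$ on a fixed small ball about the base point, and the constants depend on $L$.*

**Proof:** Suppose $f\le C_1$ on an initial part of the path. By (F2), the metric and $f$ have scale-invariant bounds of all orders on the balls $B(\gamma,cr)$, with $c=c(C_1)$. By (3.1), $\|E\|_{L^2}\le C\delta$ on each of them.

Nečas' inequality $\|Q-\text{mean}\|_{L^2}\le C\|dQ\|_{H^{-1}}$ and (2.2) give $\|Q-\text{mean}\|_{L^2}\le C\delta$. So the means over well-overlapping balls differ by at most $C\delta r^{-2}$. These differences are dominated by a geometric series, and hence $\|Q-\bar Q\|_{L^2}\le C\delta$. Interpolation gives the pointwise estimate for $(E,Q-\bar Q)$.

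Now (2.2) and $R\ge-C$ give
$$|R|+|\nabla f|^2\le2f+C_0+C(C_1)\,\delta^{9/10}r^{-2},$$
where $C_0$ is independent of $C_1$ and $2f+C_0\ge1$. Thus
$$\frac{d}{du}\sqrt{2f+C_0}\le r+C(C_1)\,\delta^{9/20}.$$
The integral of the right side is at most $L^2+o(1)$. For $C_1$ large in terms of $L$, the bound $f\le C_1$ therefore persists. $\Box$

Let $\Gamma\ne1$ be a finite subgroup of $O(4)$ acting freely on $S^3$. An *$\eta$-neck* is a sequence of embeddings $\Phi_j$, $0\le j\le j_1$, of $\{\frac14<|x|<4\}/\Gamma$ with two properties. The pulled back metric, divided by $r_j^2=4^{-j}r_0^2$, is $\eta$-close to the Euclidean metric $h_E$ in $C^5$. The map $\Phi_j^{-1}\Phi_{j+1}$ is within $1/100$ of $x\mapsto x/2$ in $C^1(\{1\le|x|\le2\})$.

**Lemma 3.2** *There are $\eta,C>0$ with the following property. Let $\epsilon\ge0$ and $m_j=2^{-j/2}+2^{-(j_1-j)/2}+\epsilon$. Suppose that on the rescaled annuli of an $\eta$-neck for $h$,*
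$$|df|_{C^3}\le\eta,\qquad|Ric_h-\tfrac12df\otimes df|_{C^3}+|\Delta_hf|_{C^3}\le m_j .$$
*Then $|Rm_h|+|df|\le Cm_j$ on the part $\{\frac12\le|x|\le2\}$ of the $j$-th rescaled annulus.*

**Proof:** Otherwise there are examples with $\eta\to0$ in which the maximum of $(|Rm|+|df|)/m_j$ tends to infinity. At the maximum $m_j\to0$, so the rescaled universal covers converge to $\mathbb R^4\setminus\{0\}$. Divide $(Rm,df)$ by its size at the maximum.

The equation $\Delta Rm=\nabla^2Ric+Rm*Rm$ and elliptic estimates give a nonzero $C^1_{loc}$ limit $(R_\infty,\alpha)$. It has harmonic components, and
$$|x|^2|R_\infty|+|x||\alpha|\le C(|x|^{1/2}+|x|^{-1/2}).$$
Homogeneous harmonic functions on $\mathbb R^4\setminus\{0\}$ have integer degrees different from $-1$. So $\alpha=0$ and $R_\infty=R_0/|x|^2$ with $R_0$ constant. The second Bianchi identity gives $x\wedge R_0=0$ for all $x$. Hence $R_0=0$, a contradiction. $\Box$

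**Proposition 3.3** *There are a finite rooted tree of orbifolds $(X_v,h_v,f_v)$, an integer $\Lambda\ge1$, scales $\delta^\Lambda\le\ell_v\le1$, and closed orbifolds $\hat M$ carrying pairs $\hat u=(\hat h,\hat f)$, with the following properties. Put $J=100\Lambda$ and $\beta=1/J$.*

*(1) The root is $X$, with $\ell=1$. The other pieces are Ricci-flat ALE, with $f_v$ constant. The orbifold $\hat M$ is formed by joining the end of each of them by a neck to a singular point of its parent. Away from these points $(\ell_v^{-2}\hat h,\hat f)\to(h_v,f_v)$ smoothly.*

*(2) A neck between scales $\ell_-\ll\ell_+$ has harmonic coordinates on $\{C\ell_-<|x|<\ell_+/C\}/\Gamma$ in which, for a constant $f_0$,*
$$|x|^k|\partial^k(\hat h-h_E,\hat f-f_0)|\le C_k\omega,\qquad\omega=(\ell_-/|x|)^{2\beta}+(|x|/\ell_+)^{2\beta}.$$

*(3) Let $r=|x|$ on the necks and $r\asymp\ell_v$ on the rest of $X_v$. Then*
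$$r^{2+k}|\nabla^k\mathcal R|\le C_k\delta^{4/5},\qquad\int_{\hat M}r^{-1}|\mathcal R|\,dV\le C\delta .\tag{3.2}$$

*(4) $|S(\hat u)-8\pi^2(1+\mathcal W_i(s)-\mu)|\le\delta^2$.*

**Proof:** *The tree.* Let $q$ be a singular point, with group $\Gamma$, of a piece of scale $\ell_+$ which has been constructed. Start an $\eta/2$-neck for $g$ near $q$, at a small fixed multiple of $\ell_+$. Continue it inward as far as possible, but for at most $|\log\delta|^{3/2}$ annuli. The number $j_1$ of annuli tends to infinity.

Its points are reached by $L$-descending paths with $L$ fixed. By Lemma 3.1, $f$ has small oscillation on it. By (2.3), Lemma 3.2 applies to $h$ with $\epsilon=\delta^{4/5}$. Elliptic estimates give the corresponding bounds for all derivatives.

These bounds yield charts in the usual way (cf. [BKN], [Oz]). On the universal cover of the $j$-th rescaled annulus, finitely many normal coordinate charts have metric $h_E+O(m_j)$ and differ by rigid motions up to $O(m_j)$. By simple connectivity they can be aligned and patched. Averaging over $\Gamma$ makes the resulting chart equivariant. Consecutive charts differ by an isometry of $\mathbb R^4/\Gamma$ up to $O(m_j)$, so they too can be aligned and patched. We obtain one chart on the neck with $h=h_E+O(m_j)$.

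There are two cases.

(a) $j_1=O(|\log\delta|)$. Let $\ell_-=r_{j_1}$. By Lemma 3.1 and (F3), rescaling by $\ell_-$ gives a Ricci-flat orbifold, on which $f$ becomes constant. It has an ALE end with group $\Gamma$, and no other end by the splitting theorem [BZ]. It is not the flat cone, since then the neck could be continued. By the Bishop–Gromov theorem, its finitely many singular points have groups of order less than $|\Gamma|$. We add it to the tree.

(b) $j_1/|\log\delta|\to\infty$. At the radius $r_*=\delta^{10}\ell_+$ we have $m_j\le C\delta^{4/5}$. Cut the neck there, interpolate $(h,f)$ to a flat metric and a constant, and fill in the flat cone. Add $\mathbb R^4/\Gamma$ as a leaf of scale $r_*$. Its vertex remains an orbifold point of $\hat M$.

The group orders decrease, so the process stops. This gives (1) and $\Lambda$.

*Coordinates.* By the choice of $\beta$ we have $m_j\le C\omega$. Take for $f_0$ a value of $f$ at the middle of the neck. We have $\Delta_{\hat h}x=O(\omega/r)$. The flat Laplacian has right inverses for the non-integer weights $r^{1\pm2\beta}$ [Bt], hence a uniformly bounded one for the weight $r\omega$. After shortening the neck by a fixed amount, a Neumann series corrects $x$ to harmonic coordinates. This proves (2).

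*The discarded part.* The pieces and necks, before cutting, map to $M$ by a local isometry. On them $r$ is comparable to the curvature scale of $M$. Indeed, by (F2) an annulus with nontrivial holonomy cannot lie in a much larger ball of small curvature.

Suppose two retained points have the same image. Join the first to the base point by a path on which $r$ never drops by more than a fixed factor, and lift its image starting from the second. The lift exists, because the necks in case (b) continue far beyond $r_*$. It ends in a fixed compact part of the root, where the map is injective. So the two points coincide, and the retained part $K$ is a subset of $M$.

Let $\chi$ be a cutoff function which falls from $1$ to $0$ on the last annuli of $K$. Then $\int|\nabla\chi|^2d\nu\le C\delta^{20}$. The Poincaré inequality gives $\nu(\{\chi<1\})\le C\delta^{20}$. By (3.1), this set contributes $O(\delta^{10})$ to $S$, and the inserted cones contribute less. This proves (4).

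In the same way, integration by parts gives $\int\chi Q\,d\nu=2(\mathcal W_i(s)-\mu)+O(\delta^{10})$. Lemma 3.1 gives $\int\chi|Q-\bar Q|\,d\nu\le C\delta$. Hence $|\bar Q|\le C\delta$, and the first bound in (3.2) follows. An unmodified annulus of radius $r$ contributes at most $C\delta r$ to the integral in (3.2), and the modified parts contribute $O(\delta^{10})$. Summation gives the second bound. $\Box$

## 4 Reduction to finite dimensions

The time variable is not used in this section, and we reuse the letter $s$. Hölder norms with weight $m$ are built from $r^k|\nabla^k\xi|/m$, and sources are measured with weight $m/r^2$. We extend $\omega$ by $\omega\asymp1$ off the necks.

**Lemma 4.1** *Let $m=r\omega$ or $m=r^{-\beta}$. Let $\mathcal P$ be second order elliptic operators on $\hat M$ which converge after rescaling to elliptic operators $\mathcal P_v$ on the pieces. Suppose they differ from the flat Laplacian on the necks by $O(\omega)$ in the scale-invariant sense. Then each $\mathcal P_v$ is Fredholm for the limiting weight, and its range has a complement of smooth compactly supported sections. If all $\mathcal P_v$ are surjective, then $\mathcal P$ has a uniformly bounded right inverse. Compactly supported terms of finite rank, and finitely many extra unknowns, may be included.*

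**Proof:** The exponents $1\pm2\beta$ and $-\beta$ are not integers, so the operators are Fredholm ([LM], [Bt]). Solving on the ends and cutting off gives the statement on the complement.

Split a source at the middle of each neck and solve on the pieces. Cut each solution off beyond the middle by a function of $(\log r)/L_0$. There the weight of the piece is at most $m$. The error operator has norm $O(1/L_0)+o(1)$, so a Neumann series applies. $\Box$

### The gauge

On each piece choose a torsion-free connection $D$. On the ends it is the flat connection of the limiting harmonic coordinates. Away from them it is the Levi-Civita connection of $h_v$, and in between it is a convex combination of the two. These define $D$ on $\hat M$. Put
$$Z(h)=h^{ab}(\nabla^h-D)_{ab}.$$
Then $Z(h_v)=0$. After rescaling, $Z(\hat h)$ is supported in fixed compact parts of the pieces and tends to zero.

The field $-Z(h)$ is the tension field of the identity $(\hat M,h)\to(\hat M,D)$. Apply Lemma 4.1, with $m=r\omega$, to the linearized tension field. Let $Y_\alpha$ span the compactly supported complements. The implicit function theorem gives a diffeomorphism $\exp^D\xi$, with $\xi=o(r\omega)$, after which
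$$Z(\hat h)=\hat c\cdot Y:=\sum_\alpha\hat c_\alpha\,\ell_{v(\alpha)}^{-2}Y_\alpha,\qquad\hat c\to0 .$$
Proposition 3.3 remains true for any fixed number of derivatives. Define
$$\tilde S(c,u)=S(u)-\tfrac12\int|Z(h)-c\cdot Y|_h^2\,dV_h,\qquad u=(h,f).\tag{4.1}$$
At $(\hat c,\hat u)$ the functionals $\tilde S$ and $S$ agree to first order.

Let $\mathcal E(u)$ be the Euler–Lagrange density of $\tilde S$, computed on each piece in its own scale. Up to an invertible algebraic factor, its second order part is that of $(Ric-\frac12\mathcal L_Zh,\ \Delta f)$. By DeTurck's computation this is a diagonal multiple of $h^{ab}D_aD_bu$.

### The necks

Fix a small $\varepsilon>0$, and cut each neck at $|x|=\varepsilon\ell_+$ and $|x|=\ell_-/\varepsilon$. What remains is, after rescaling, a fixed compact orbifold $B$ with boundary. On the neck put
$$|x|=\rho_0e^{-s},\quad0\le s\le2JT,\qquad\rho_0=\varepsilon\ell_+,\qquad\ell_-=\varepsilon^2e^{-2JT}\ell_+ .\tag{4.2}$$
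Write $u$ there for the components of $(h-h_E,f-f_0)$, which are $\Gamma$-equivariant functions on $[0,2JT]\times S^3$. The equation $\mathcal E=0$ reads
$$u_{ss}-2u_s+\Delta_{S^3}u=\mathcal N .\tag{4.3}$$
Here $\mathcal N$ is analytic in $f_0$, in $\rho=\rho_0e^{-s}$, and in the $2$-jet of $u$. It is affine in the second derivatives and at least quadratic in $(\rho,u)$. Its Taylor coefficients are polynomials on $S^3$.

On spherical harmonics of degree $l$ put
$$u^-_l=\frac{(l+2)u_l-\partial_su_l}{2l+2},\qquad u^+_l=\frac{lu_l+\partial_su_l}{2l+2}.$$
Then (4.3) becomes
$$\partial_su_l^-=-lu_l^--\frac{\mathcal N_l}{2l+2},\qquad\partial_su_l^+=(l+2)u_l^++\frac{\mathcal N_l}{2l+2}.\tag{4.4}$$
The *incoming data* $d$ consist of $(u_l^-(0))_{l\ge1}$ and $u^+(2JT)$ in $H^{9/2}(S^3)$, together with $\zeta=e^Tu_0^-(JT)$, $\rho_0$, and $f_0-\lim f_0$. The *outgoing data* are $u^+(0)$, $u_0^-(0)$ and $u^-(2JT)$. Together they determine the Cauchy data at both ends.

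**Lemma 4.2** *Let $F=\sum_{j\in\mathbb Z}F_j(T)e^{-jT}$ be a finite sum with polynomial coefficients. If $|F|\le1$ on*
$$\Omega^*=\{\operatorname{Re}T\ge1+\log(1+|\operatorname{Im}T|)\},$$
*then the norm (2.4) of $F$ is at most $C$. Here $A$ and $C$ are absolute constants.*

**Proof:** Boundedness shows that $F_j=0$ for $j<0$ and that $F_0$ is a constant of modulus at most $1$. The function $\varphi(p)=\int_1^\infty Fe^{pT}dT$ extends meromorphically from $\operatorname{Re}p<0$, and
$$F_j(T)e^{-jT}=-\operatorname{Res}_{p=j}\varphi(p)e^{-pT}.$$
Move the contour to the upper or lower boundary of $\Omega^*$, according to the sign of $\operatorname{Im}p$. For $|p-j|\le\frac12$ this gives
$$|\varphi(p)|\le C^{j+1}\int_0^\infty(1+y)^{j+1}e^{-y|\operatorname{Im}p|}dy\le C^{j+1}(j+1)!\,|\operatorname{Im}p|^{-j-2}.$$
So $\deg F_j\le j+1$. Since $\log|\varphi|$ is subharmonic off the poles and $\log|\operatorname{Im}p|$ is locally integrable, $|\varphi|\le C^{j+1}(j+1)!$ on $|p-j|=\frac14$. This bounds the coefficients of $F_j$ as required.

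On $\partial\Omega^*$ we have $|e^T|\le e(1+|T|)$, so $|R_kF|\le C|k+T|^{Ak}$ there. As $R_kF$ grows polynomially in $\Omega^*$, the Phragmén–Lindelöf principle extends this bound to the interior. $\Box$

For $T\in\Omega^*$ and $0\le\sigma\le2J\operatorname{Re}T$, use the contour
$$s(\sigma)=\sigma+2Ji\,\chi(\sigma)\operatorname{Im}T,$$
where $\chi$ rises linearly from $0$ to $1$ on the central unit interval. It passes through $0$, $JT$ and $2JT$. Put $\kappa=e^{-\beta\sigma}+e^{-\beta(2J\operatorname{Re}T-\sigma)}$. The point of this choice is that
$$\kappa\,|s'|\le C\quad\text{for all }T\in\Omega^*.\tag{4.5}$$
With $\partial_s=\partial_\sigma/s'$, define
$$\|u\|_{\mathcal X}=\sup\kappa^{-1}\big(|u|_{H^{9/2}}+|u_s|_{H^{7/2}}\big)+\big\|\kappa^{-1}\big(|u|_{H^5}+|u_s|_{H^4}+|u_{ss}|_{H^3}\big)\big\|_{L^2(d\sigma)}.$$

**Lemma 4.3** *For small $d$, uniformly in $T$, equation (4.3) has a unique small solution in $\mathcal X$ with incoming data $d$. Its outgoing data $\mathcal D(T;d)$, and its contribution to $\tilde S$, are power series in $d$ whose $m$-th coefficients have norm at most $C^m$ in $\mathcal G$. The linear term of $\mathcal D$ vanishes at $T=\infty$.*

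**Proof:** Integrate (4.4) along the contour, starting where the data are prescribed. The kernels are bounded by $e^{-l|\sigma-\sigma'|}$ and $e^{-(l+2)|\sigma-\sigma'|}$, while $\kappa(\sigma')/\kappa(\sigma)\le e^{\beta|\sigma-\sigma'|}$. For $u_0^-$ we integrate away from the middle, and then $\kappa(\sigma')/\kappa(\sigma)\le2e^{-\beta|\sigma-\sigma'|}$. The inequalities of Young and Cauchy–Schwarz give
$$\|u\|_{\mathcal X}\le C|d|+C\big\|\kappa^{-1}|s'|\,|\mathcal N|_{H^3}\big\|_{L^2}.$$
Since $H^3(S^3)$ is an algebra, (4.5) bounds the last term by $C(\|u\|_{\mathcal X}+|\rho_0|)^2$, with the corresponding Lipschitz estimate. The contraction principle gives $u$, holomorphic in $d$ on a fixed ball. So $\mathcal D$ is uniformly bounded there. So is the action, whose integrand carries the factor $e^{-2s}$. Their $m$-th Taylor coefficients are therefore bounded by $C^m$ on $\Omega^*$.

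Evaluate a coefficient on data with finitely many spherical harmonics. By induction on $m$, the corresponding term of $u$ is a finite sum of terms $s^jT^ke^{j's+k'T}$ with integer exponents, given by the same formula for all $T$. So Lemma 4.2 applies after composing with any linear functional. Such data are dense, which proves the bounds in $\mathcal G$. The last assertion follows from (4.4) with $\mathcal N=0$. $\Box$

### The reduced function

Let $\varphi_\alpha$ be finitely many smooth densities, dual to $u$ and supported in the interior of $B$. Put $\Pi_\alpha u=\int\varphi_\alpha\cdot u$, in the scale of the piece. We consider
$$\mathcal E(u)=\sum\sigma_\alpha\varphi_\alpha\tag{4.6}$$
on the orbifold glued with neck parameters $T=(T_1,\dots,T_N)$. Let
$$e=(u|_B,\ \sigma,\ c,\ (\ell_v),\ (\zeta),\ (f_0)),\qquad u|_B\in H^5(B).$$
Let $e_\infty$ be the limit of these data for $\hat u$, with $\sigma=0$. Let $\mathcal L_v$ be the linearization of $\mathcal E$ on $X_v$ at the limit.

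**Proposition 4.4** *One can choose $\varepsilon$ and the $\varphi_\alpha$ so that the following hold.*

*(1) Each $\mathcal L_v+\Pi^*\Pi$ is invertible for the weight $r^{-\beta}$.*

*(2) The solutions of (4.6) which are small in $\mathcal X$ on the necks, with $T$ large and $e$ near $e_\infty$, form a family $e(T,z)$, where $z$ is finite-dimensional and $e(\infty,0)=e_\infty$. On this family the functions $c$, $\sigma$, $\Pi u$ and*
$$G=\tilde S+\tfrac12\sum\ell_{v(\alpha)}^2\sigma_\alpha^2$$
*belong to $\mathcal A(U)$ for some box $U$.*

**Proof:** Let $\Phi(T,e)$ have three components: $\mathcal E(u)-\sum\sigma_\alpha\varphi_\alpha\in H^3(B)$; the outgoing data of $u|_B$ minus $\mathcal D(T;d(e))$; and the relations (4.2) between the scales. Its zeros are the required solutions, since the Cauchy data match and elliptic regularity applies.

Consider the derivative of $\Phi(\infty,\cdot)$ at $e_\infty$. We have $d(e_\infty)=O(\varepsilon^{2\beta})$. So on unit collars of $\partial B$, the derivative in $u$ is an $O(\varepsilon^{2\beta})$ perturbation of the model problem which prescribes the left side of (4.3) and the outgoing data.

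For a function supported in a collar, (4.4) bounds the remaining boundary data by the source. The model therefore has the usual $H^5$ estimate. It also has a bounded right inverse on the collar: solve the equation and add homogeneous modes. Both properties persist for small $\varepsilon$. With interior elliptic theory, they show that the derivative is Fredholm, and that its range has a complement of smooth sources supported in the interior of $B$. Include these among the $\varphi_\alpha$. The derivative is then surjective.

The operator $\mathcal L_v$ is formally self-adjoint and has no indicial roots in $(-2,0)$. So its cokernel is identified with its kernel. For small $\varepsilon$ we can add more $\varphi_\alpha$ to make $\Pi$ injective on this kernel. Multiplying all $\varphi_\alpha$ by a small constant then gives (1).

The Taylor coefficients of $\Phi(T,\cdot)-\Phi(\infty,\cdot)$ are sums of functions of one $T_j$ with no term of order zero. Their norms (2.4) become as small as we wish when $a$ and $A$ are increased. So the contraction which proves the implicit function theorem can be carried out in $\mathcal G^N(H^\infty(D;\,\cdot\,))$, with $z\in D$ a coordinate on the kernel. This gives $e(T,z)$. Substitution in the power series for the action on $B$ and on the necks gives $G\in\mathcal A(U)$. $\Box$

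## 5 The proof of Theorem 1.1

We first compare $\hat u$ with the family. Since $\psi$ gains only logarithms, the gradient estimate below must lose no power of $\delta$.

**Lemma 5.1** *There are real $p_i\to(\infty,0)$ with*
$$|G(p_i)-S(\hat u)|\le C\delta^{3/2},\qquad\|\nabla G\|(p_i)\le C\delta .$$

**Proof:** Let $\hat T$ be the neck parameters of $\hat M$. Identify necks of nearby lengths by stretching their central unit segments, keeping the components of $u$. For $\theta=(T,c,y)$ put
$$F(\theta,u)=\tilde S+\tfrac12\sum\ell_{v(\alpha)}^2(\Pi_\alpha u-y_\alpha)^2 .$$
Its critical points in $u$ are the solutions of (4.6) with $\sigma=y-\Pi u$, and the critical value is $G$. Let $\hat\theta=(\hat T,\hat c,\Pi\hat u)$. At $(\hat\theta,\hat u)$ the functions $F$ and $S$ agree to first order in all variables.

By Lemma 4.1 and Proposition 4.4(1), the Hessian $F_{uu}$ has a uniformly bounded right inverse for the weight $r^{-\beta}$. It has index zero, so this is an inverse. By the choice of $\beta$,
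$$r^{-\beta}\le C\delta^{-1/100},\qquad e^{\hat T_j}\le C\delta^{-1/100}.$$
By (3.2), Newton's method gives a critical point $\hat u+v$ of $F(\hat\theta,\cdot)$, with $|v|\le\delta^{3/4}$ in the unweighted scale-invariant $C^6$ norm. Since $\delta^{3/4}=o(\omega)$, this solution is small in $\mathcal X$ on the necks, and its data tend to $e_\infty$. So it is the member of the family at a parameter $p_i\to(\infty,0)$.

For $\theta$ near $\hat\theta$ there is a unique nearby critical point $u(\theta)$. Let $\tilde G(\theta)$ be its value. By local uniqueness, $G=\tilde G(T,c,\sigma+\Pi u)$ near $p_i$.

Differentiate the critical point equation. The sources produced by $\partial_c$ and $\partial_y$ are bounded in the scale-invariant sense. So is the source produced by $\partial_{T_j}$, and it is supported where $r\le Ce^{-JT_j}$. Hence, with the corresponding bounds for derivatives,
$$|\partial_cu|+|\partial_yu|+e^{T_j}|\partial_{T_j}u|\le Cr^{-\beta}.\tag{5.1}$$

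Put $\hat F(\theta)=F(\theta,u(\theta)-v)$. As $u(\theta)$ is critical for every $\theta$, the difference $\hat F-\tilde G$ is a Taylor remainder of second order in $v$. The second and third derivatives of $F$ are bounded in the unweighted $C^2$ norm, because $\int r^{-2}dV\le C$. So at $\hat\theta$,
$$|\hat F-\tilde G|\le C\delta^{3/2},\qquad|\partial_\theta(\hat F-\tilde G)|\le C\delta^{3/2-1/100}\le\delta\min_je^{-T_j}.$$
Also $\hat F(\hat\theta)=S(\hat u)$, which proves the first claim.

Finally, $\partial_\theta\hat F(\hat\theta)$ is the pairing of $\mathcal R$ with the total variation of $(h,f)$. This variation is $\partial_\theta u$, plus, in the direction $T_j$, the change of metric caused by stretching. The latter is bounded and supported where $r\le Ce^{-JT_j}$. By (5.1) and the integral bound in (3.2),
$$|\partial_c\tilde G|+|\partial_y\tilde G|+\sum_je^{T_j}|\partial_{T_j}\tilde G|\le C\delta .$$
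The functions $c$ and $\sigma+\Pi u$ lie in $\mathcal A(U)$, so $\|\nabla\cdot\|$ is bounded on them. The chain rule finishes the proof. $\Box$

**Proof of Theorem 1.4:** It suffices to show that every sequence with $w_i>0$ has a subsequence on which $\delta_i\psi'(w_i)\to\infty$.

If $w\le\delta^{5/4}$, then $\delta\psi'(w)\ge c_1\delta\psi_1'(\delta^{5/4})\to\infty$. Otherwise, Proposition 3.3(4) and Lemma 5.1 give $G_\infty=8\pi^2$ and $|G(p_i)-G_\infty|\ge w$. Theorem 2.2 and the concavity of $\psi$ again give $\delta\psi'(w)\to\infty$.

Now $\delta=\delta_i+w$, and $w\psi'(w)\le\psi(w)\to0$. Since $w_i\le w$, we get $\delta_i\psi'(w_i)\to\infty$. $\Box$

**Proof of Theorem 1.1:** We treat both limits together. By Perelman's monotonicity, or by the noncollapsing assumption in (2), the rescaled flows have a uniform $Y$. Let $\Xi(s)$ be the Gromov–Prokhorov distance from $(M,g(s),\nu)$ to $X$. It is continuous in $s$. The function $w(s)=|\mathcal W(s)-\mu|$ is monotone and tends to $0$. Let $a\ge b$ be its values at the ends of $[s,s+1]$, so that $\delta(s)^2=a-b$.

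There is $\epsilon_0>0$ such that $b=0$ or $\delta(s)\psi'(b)\ge1$, whenever $|s|$ is large and $\Xi(s)\le\epsilon_0$. Otherwise a sequence of counterexamples would subconverge to a compact tangent flow, contradicting Theorem 1.4.

Consider such an $s$. If $b>a/2$, then
$$\delta(s)\le(a-b)\psi'(b)\le2(a-b)\psi'(a)\le2(\psi(a)-\psi(b)).$$
If $b\le a/2$, then $\delta(s)\le4(\sqrt a-\sqrt b)$. So over any interval $I$ of such times,
$$\int_I\delta(s)\,ds\le\sup_{I+[0,1]}\big(2\psi(w)+4\sqrt w\big).\tag{5.2}$$

By hypothesis $\Xi(s_i)\to0$ along some sequence. Suppose $\limsup\Xi>\epsilon_1$, where $0<\epsilon_1\le\epsilon_0$. Let $s_i'$ be the first time beyond $s_i$, in the direction of the limit, with $\Xi(s_i')=\epsilon_1$. A subsequence gives a tangent flow $X'$ at distance $\epsilon_1$ from $X$. But (5.2) and Proposition 2.1 show that $X'$ is isomorphic to $X$. Hence $\Xi\to0$, and every tangent flow is $X$. $\Box$

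## 6 The gradient inequality for the reduced function

This section is independent of the geometry, and its notation is separate.

Fix a nonprincipal ultrafilter. Statements about sequences are meant for almost all $i$, and limits are taken along it. A *point* is a real sequence $p=(T,z)$ with all $T_j\to\infty$ and $z\to z^*$. We call the $T_j$ *long* variables, and write $\mathcal A$ for the ring of germs defined by the boxes centred at $z^*$. Any real sequence in a strictly smaller box is a point, once its bounded $T_j$ are counted among the $z$. The values $f(p)$ lie in the ultrapower field of $\mathbb R$.

Choose $H=(H_1,\dots,H_m)$ in $\mathcal A$, vanishing at $p$, with an $m\times m$ Jacobian minor $\Delta(p)\ne0$, and with $m$ maximal. Call $V=\{H=0,\Delta\ne0\}$ the *locus* of $p$, and put $\dim p=\dim V$. Cramer's rule gives vector fields with coefficients in $\mathcal A$ which span $TV$. By maximality they preserve the ideal of functions vanishing at $p$. The same definitions apply to any subring closed under differentiation.

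Let $\mathbf k\supset\mathbb R$ be a Hardy field of analytic germs at $s=+\infty$, that is, a field of such germs closed under differentiation. Call it *regular* if the following hold.

(a) For every $L$, each $h\ne0$ extends without zeros to a half-strip $\{\operatorname{Re}s>s_L,\ |\operatorname{Im}s|<L\}$, with $h'/h$ bounded there.

(b) Each $h\to+\infty$ exceeds some iterated logarithm of $s$.

The real closure of a regular field is regular. Indeed, a root $h$ of an irreducible polynomial $\sum a_jZ^j$ extends to the half-strips, since the discriminant and the nonzero coefficients have no zeros there. At each point $\log|h|$ is within a bounded distance of one of the Lipschitz functions $(j-j')^{-1}\log|a_{j'}/a_j|$. This gives (b). It also shows that the harmonic function $\log|h|$ has bounded oscillation on unit discs, which gives (a).

A *regular curve* is an analytic curve $\gamma(s)\to(\infty,z^*)$ with two properties. All $f\circ\gamma$, $f\in\mathcal A$, lie in a regular field $\mathbf k$. And $t'\to\infty$ whenever $t\in\mathbf k$, $t\to+\infty$ and all $T_j=o(t)$.

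For such a $t$, property (a) for $t'$ shows that $t$ can be inverted on discs whose radii tend to infinity. So we may use $t$ as parameter. Then $\gamma$ extends to half-strips of any width, with $\operatorname{Im}T_j\to0$ and $z\to z^*$. On them,
$$\frac{d\log h}{dt}\to0\qquad(0\ne h\in\mathbf k).\tag{6.1}$$

**Proposition 6.1** *Every point $p$ has the following properties.*

*(i) Let $H_1,\dots,H_l\in\mathcal A$ vanish at $p$ with independent differentials, and let $f\in\mathcal A$. If the order of vanishing of $f|_{\{H=0\}}$ at $p_i$ tends to infinity, then $f$ vanishes on $\{H=0\}$ near $p_i$.*

*(ii) Let $\tau\to\infty$, with all $T_j=o(\tau)$. There are $c>0$ and a point $y$ with $|y-p|\le e^{-c\tau}$, such that each $f\in\mathcal A$ has $f(y)=0$ or $|f(y)|=e^{o(\tau)}$.*

*(iii) If $\dim p=0$, then $p$ is constant. If $\dim p=1$, the $p_i$ lie on a regular curve.*

By (i), a function vanishing at $p$ vanishes on the locus near $p_i$. This also holds for subrings closed under differentiation. We shall use induction on the number $N$ of long variables. Put $\xi=(e^{-T},z)$.

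**Lemma 6.2** *Assume (i) for at most $N$ long variables. Let $\mathcal B\subset\mathcal A(U)$ be a countable ring, closed under differentiation and containing $\xi$, $b$ and $\sigma$. Let $\sigma_i\in\mathbb R$, and put $\phi_a=b^{-2}+a\cdot\xi$. For almost every $a$ the following holds.*

*Let $q$ be a real sequence in a smaller box, with $b(q)\ne0$ and $\sigma(q_i)=\sigma_i$. Let $V$ be its locus for $\mathcal B$. If $q_i$ is a local minimum of $\phi_a$ on $V\cap\{\sigma=\sigma_i\}$, then $\dim q\le1$. If $\sigma$ is constant, then $\dim q=0$.*

**Proof:** Tuples from $\mathcal B$, with or without $\sigma-\sigma_i$, cut out countably many manifolds where their differentials are independent. As $\xi$ is an embedding, almost every $\phi_a$ is Morse on all of them.

If $d\sigma|_V$ vanishes at $q$, then $\sigma$ is locally constant on $V$ by (i). Otherwise the slice has codimension one in $V$. In both cases, differentiate $\phi_a$ along the Cramer fields tangent to the slices and multiply by $b^3$. We obtain functions in $\mathcal A$ which vanish at $q$ and whose differentials span the cotangent space of the slice. $\Box$

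For a smaller box $U'$, with parameters $a'$ and $r'$, put
$$b_{U'}=\prod_je^{-T_j}(e^{-a'}-e^{-T_j})\prod_l\big(r'^2-(z_l-z_l^*)^2\big).$$
Take $b=\Delta b_{U'}$ and minimize $\phi_a$ on the real component of $V\cap U'$ containing $p_i$. The minimum exists, since $b^{-2}$ is proper there. If (i) and (iii) hold, Lemma 6.2 shows that the minimizers are constant. Hence
$$\text{almost all }p_i\text{ lie in one component of the locus in }U'.\tag{6.2}$$

**Proof of Proposition 6.1:** Let $N\ge1$, and assume the proposition for fewer long variables. The case $N=0$ is treated at the end.

*Step 1. New coordinates.* Let $T_1$ be the largest long variable, and put $\alpha_j=\lim T_j/T_1$. Replace $T_1$ by $z_0=1/T_1$. Replace each other $T_j$ with $\alpha_j>0$ by $\pm(T_j-\alpha_jT_1)$, with the sign chosen so that it is bounded or tends to $+\infty$. Now $p$ has at most $N-1$ long variables $S_j$, all of them $o(T_1)$. Let $\mathcal A'$ be the ring in these coordinates.

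Let $y$ be given by (ii) with $\tau=T_1$, and let $V=\{H=0,\Delta\ne0\}$ be its locus, of codimension $m$. We have $|\Delta(y)|=e^{o(T_1)}$. So we can move $y$ along $V$ by $O(e^{-cT_1})$ until it agrees with $p$ in the coordinates not involved in $\Delta$. By (i), this preserves the conclusion of (ii). Thus
$$p=y+w,\qquad w\in\mathbb R^m,\qquad|w|\le e^{-ct},$$
where $t=1/z_0$ is regarded as a function on $V$. The map $(\eta,w)\mapsto\eta+w$ is a local diffeomorphism on $V\times\mathbb R^m$. Put $x=e^{-t}$.

Let $K$ be the field generated by the values of $\mathcal A'$ at $y$. Its nonzero elements have size $e^{o(t)}$. For a small box $U$, let $Z_U$ be the component of the complex manifold $V\cap U$ containing the $y_i$, which exists by (6.2). A function in $\mathcal A'(U)$ which vanishes at $y$ vanishes on $Z_U$.

*Step 2. A ring of expansions.* Consider a number $f$ together with a formal series $\sum_{\gamma\ge0}c_\gamma X^\gamma$ of locally finite support. For $k\ge1$ and $|x|\le\vartheta\le1$ put
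$$\|f\|_{k,\vartheta}=\sum_{\gamma<k}|c_\gamma|\vartheta^\gamma+(\vartheta/|x|)^k\Big|f-\sum_{\gamma<k}c_\gamma x^\gamma\Big| .$$
This is the infimum of $\sum|c'_\gamma|\vartheta^\gamma$ over finite sums with value $f$ at $x$ and with $c'_\gamma=c_\gamma$ for $\gamma<k$. So it is submultiplicative.

Choose a box $U$, a number $M\ge2$, and a multiple $b\in\mathcal A'(U)$ of $\Delta z_0\prod e^{-S_j}$ with $b(y)\ne0$ and $|b|\le\frac12$. Put $\theta=|b(\eta)|/k$. Call $(\eta,k)$ *admissible* if
$$\eta\in Z_U,\qquad|\operatorname{Im}t|<\operatorname{Re}t/M,\qquad k\ge1,\qquad\theta^M>|x| .$$

Let $\mathcal O_m$ be the set of formal series $\sum c_{\gamma\beta}(y)X^\gamma w^\beta$ over $K$, with $\gamma$ in a locally finite subset of $[0,\infty)$, which have a *realization* for some such choice. This means the following. The $c_{\gamma\beta}$ lie in $\mathcal A'(U)[1/b]$. There are functions $f_\beta$, holomorphic where $(\eta,1)$ is admissible and real at real points. For some $C$ and positive weights $a_0\le M,a_1,\dots,a_m$, all admissible pairs satisfy
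$$\|f\|_a:=\sum_\beta\theta^{a_1\beta_1+\dots+a_m\beta_m}\|f_\beta(\eta)\|_{k,\theta^{a_0}}\le\theta^{-C}.\tag{6.3}$$
Here $f_\beta$ is paired with $\sum_\gamma c_{\gamma\beta}X^\gamma$.

Condition (6.3) persists when we shrink $U$, multiply $b$ by a further factor of modulus at most $1$, or increase $M$ and the weights. So $\mathcal O_m$ is a ring, invariant under real linear changes of $w$. Since $|b(y)|=e^{o(t)}$ and $|w|\le e^{-ct}$, a realization $\sum f_\beta w^\beta$ is analytic near $(y_i,w_i)$.

Every $F\in\mathcal A$ is a realization. To see this, expand $F$ in each $T_j$ with $\alpha_j>0$ to order $\lceil k/\alpha_j\rceil$, remainder included. Substitute $e^{-T_j}=x^{\alpha_j}e^{-s_j(\eta,w)}$. For large $M$ and $|w|\le|b|^C$, the $T_j$ stay in the domain of $F$, and $|T_j|,|e^{-s_j}|\le|b|^{-C}$. By (2.4), the term of multi-order $n$ has coefficient at most $C\theta^{-C|n|}$. The sum against $\theta^{a_0\alpha\cdot n}$ is bounded if $a_0$ is large. Cauchy's estimate in $w$ gives (6.3).

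*Step 3. A realization of the zero series vanishes near $(y_i,w_i)$.* In this case all $c_{\gamma\beta}$ vanish on $Z_U$. So for admissible pairs,
$$|f_\beta|\le\theta^{-C_\beta}\big(|x|/\theta^M\big)^k.\tag{6.4}$$
We may suppose that $b$ contains a factor $b_{U'}$. Assume that some $f_{\beta_i}$ is not identically zero near $y_i$.

By (6.2), $t$ is not locally constant on $V$ near $y_i$. Choose a real $y_i'$ very close to $y_i$, such that $f_{\beta_i}(y_i')\ne0$ and $t(y_i')$ is a regular value of $t$. Let $C_i$ be the component through $y_i'$ of the real manifold
$$V\cap\{t=t(y_i'),\ |b|^M>x\}.$$
For $|a|\le1$, the function $\phi_a$ attains its minimum on $C_i$ at a point $q_i$ with $|b(q_i)|\ge c|b(y_i)|$.

For almost every $a$ we have $f_{\beta_i}(q_i)\ne0$ for all $i$. Indeed, the pairs $(\eta,a)$ with $\eta$ critical for $\phi_a$ form an affine bundle over $C_i$, of the same dimension as the space of $a$. The part lying over the zeros of $f_{\beta_i}$ is a null set.

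The sequence $q$ is not constant. By Lemma 6.2 with $\sigma=z_0$, and by (iii), it lies on a regular curve. This curve lies in $\{H=0\}$, since a germ in a Hardy field with arbitrarily large zeros vanishes. The lower bound for $b$ shows that its long variables are $o(t)$.

Use $t$ as parameter. By (6.1), on every half-strip the curve eventually lies in $Z_U$ and has $|b|=e^{o(\operatorname{Re}t)}$. So $k=e^{\operatorname{Re}t/4M}$ is admissible, and (6.4) gives
$$|f_\beta|\le C\exp\big(-e^{\operatorname{Re}t/4M}\big).$$
On a half-strip with $L>2\pi M$, the Phragmén–Lindelöf principle forces $f_\beta=0$. By analyticity, all $f_\beta$ vanish on a common tail of the real curve. This contradicts $f_{\beta_i}(q_i)\ne0$.

So the elements of $\mathcal K_m=\mathcal O_m[1/X]$ have well-defined germs at $(y_i,w_i)$.

*Step 4. Weierstrass division.* Let $0\ne f\in\mathcal K_m$. Divide it by the lowest power $X^{\gamma_0}$ which occurs. This preserves (6.3), as one sees by using $k+\gamma_0$ in place of $k$ and increasing the weights and $M$. After a real linear change of $w$ and division by an element of $K$,
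$$f=w_m^l-e,$$
where each monomial of $e$ contains $w_m^{l+1}$, another $w_j$, or a positive power of $X$. If $m=0$, take $l=0$ and read $a_m=1$ below.

Increase $a_0,\dots,a_{m-1}$ so that all these monomials, and $X$ itself, have weight at least $(l+1)a_m$. Multiplying all weights by a large $\lambda$ gives
$$\|e\|_{\lambda a}\le\theta^{(\lambda-1)(l+1)a_m-C}\le\tfrac12\theta^{\lambda la_m}.$$
Let $\mathsf Q$ denote the quotient on division by $w_m^l$. The operator $h\mapsto\mathsf Q(eh)$ has norm at most $\frac12$ for every admissible pair, and it raises formal weights. So its Neumann series converges in (6.3), and each formal coefficient is a finite sum.

It follows that every element of $\mathcal K_m$ is congruent modulo $f$ to a polynomial in $w_m$ over $\mathcal K_{m-1}$ of degree less than $l$. In particular $f$ divides a monic polynomial, and $\mathcal K_0$ is a field. Rückert's induction [GR] shows that $\mathcal K_m$ is Noetherian.

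Let $\mathfrak p\subset\mathcal K_m$ be the ideal of $(y,w)$. We claim that, after a linear change of $w$, there is $d\le m$ with two properties. The ring $\mathcal K_m/\mathfrak p$ is a finite extension of $\mathcal K_d$. And the localization of $\mathfrak p$ at $\mathfrak p$ has $m-d$ generators whose differentials at the point are independent.

If $\mathfrak p=0$, take $d=m$. Otherwise divide by a nonzero element of $\mathfrak p$, and apply induction to $\mathfrak p\cap\mathcal K_{m-1}$. Add to its generators a lift of the minimal polynomial of the value of $w_m$. The $w_m$-derivative of this polynomial is nonzero at the point. This proves the claim.

*Step 5. Proof of (i).* We may include $H_1,\dots,H_l$ among these generators. Suppose $f\notin(H)$ in the local ring. By Krull's theorem there is a largest $n$ with $f\in(H)+\mathfrak p^n$. Modulo $(H)$, the element $f$ is then a form of degree $n$ in the other generators, with a coefficient outside $\mathfrak p$. So its order on $\{H=0\}$ is exactly $n$, a contradiction.

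*Step 6. Proof of (ii).* We keep $y$ and move $w$, by induction on $m$, so that all nonzero values of $\mathcal K_m$ have size $e^{o(\tau)}$. The elements of $\mathcal K_m$ and their $w$-derivatives are $O(e^{Ct})$. The nonzero values of $\mathcal K_0$ have size $e^{O(t)}$, and $t=o(\tau)$.

If no nonzero element has value $O(e^{-c\tau})$, there is nothing to do. Otherwise some monic polynomial in $w_m$ has such a value. Move $w_1,\dots,w_{m-1}$ by induction. The polynomial then has a complex root within $e^{-c'\tau}$ of $w_m$.

Every nonzero number algebraic over the new values of $\mathcal K_{m-1}$ has size $e^{o(\tau)}$. So the imaginary part of the root is zero. Move $w_m$ to this root. By division, all values of $\mathcal K_m$ are now such algebraic numbers.

*Step 7. Proof of (iii).* By Step 4, $\dim p\ge\dim y+d$. Also $\dim y\ge1$, since $y$ is not constant. So $\dim p\geq1$, and equality implies $\dim y=1$ and $d=0$.

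In that case $y$ lies on a regular curve, which we parametrize by $t$. Include the Jacobian of $(H,z_0)$ in $b$. Near each point of a slightly smaller admissible domain, $Z_U$ is then a graph over a $t$-disc of radius $|b|^C$, on which $|b|$ and $|x|$ vary by a factor at most $2$. Apply Cauchy's formula to the coefficients, and to the remainders divided by $x^k$. It shows that $\mathcal K_0$ is closed under $d/dt$.

By (6.3) and (6.1), a nonzero element of $\mathcal K_0$ has the form $c_\gamma e^{-\gamma t}(1+o(1))$ on half-strips. This gives (a). It also gives (b), since $t$ is at most exponential in the old parameter. So $\mathcal K_0$ is a regular field on the curve.

The value of each $w_j$ is a root of an irreducible polynomial $P_j$ over $\mathcal K_0$. So it lies on one real branch $w_j(t)$ in the real closure, and $|w_j(t)|\le e^{-ct}$ for large $t$. The $m$ elements $P_j(w_j)$ have independent differentials, so they generate $\mathfrak p$ locally. Hence $\mathfrak p$ vanishes on the curve $y(t)+w(t)$, and every element of $\mathcal A$ restricts to an element of the real closure of $\mathcal K_0$. Since $T_1\sim t$, l'Hôpital's rule shows that this curve is regular.

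*The case $N=0$.* Use $\mathcal K_m=\mathbb R\{w\}$, with $w=z-z^*$, and classical Weierstrass division. The claim in Step 4 and Steps 5 and 6 apply as written, and $\dim p\ge d$. If $d=0$, the point is constant. If $d=1$, Puiseux's theorem gives a curve whose coordinates are convergent series in $e^{-s}$, and such a curve is regular. $\Box$

**Proof of Theorem 2.2:** Put $\Theta=\|\nabla G\|^2$. Both $G$ and $\Theta$ extend continuously to a smaller closed real box, including the faces on which some $T_j=\infty$. On such a face they belong to the class with fewer long variables, and $\Theta$ is $\|\nabla G\|^2$ for the face.

Minimize $\Theta$ on the compact set $\{G=G(p_i)\}$. Among the minimizers, let $q_i$ minimize $a\cdot\xi$ for a generic $a$. Almost all $q_i$ have the same infinite coordinates, and we work in that face.

Let $\mathcal B$ contain $G$, $\Theta$, $\xi$ and the functions defining the box, and let $V$ be the locus of $q$ for $\mathcal B$. By (i), $V$ lies in the closed box near $q_i$. The derivatives of $\Theta$ along the level sets of $G|_V$ vanish at $q$, and hence on $V$ near $q_i$. So near $q_i$ the set $V\cap\{G=G(p_i)\}$ consists of minimizers. Lemma 6.2, with $b=1$ and $\sigma=G$, gives $\dim q\le1$. Since $G(q_i)$ is not constant, $q$ lies on a regular curve.

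On this curve put $g=|G-G_\infty|$. Let $\lambda$ be the sum of the distances of the coordinates $e^{-T_j/2}$, $z_l$ from their limits. Both germs lie in a regular field and tend to zero. The coordinates are eventually monotone, so
$$|g'|\le2\sqrt\Theta\,|\lambda'| .$$
By (a), $\log(1/g)\le Cs$. By (b), $1/\lambda$ exceeds an iterated logarithm of $s$. So $\lambda=o(\psi_K(g))$ for some $K$.

Logarithms can be adjoined to a Hardy field, and l'Hôpital's rule holds there in both directions [Ro]. Hence $|\lambda'|=o(\psi_K'(g)|g'|)$, and $\sqrt\Theta\,\psi_K'(g)\to\infty$ along the curve. Finally $\Theta(p_i)\ge\Theta(q_i)$, $G(p_i)=G(q_i)$, and $\psi'\ge c_K\psi_K'$. The ultrafilter was arbitrary, so the theorem follows. $\Box$
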